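\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\ko}{\mathfrak{o}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rdeg}{rdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\epsilon}{\varepsilon}

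\title[Torsion on quaternionic abelian surfaces]{Polynomial bounds for torsion on abelian surfaces with quaternionic multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be an indefinite quaternion division algebra over $\Q$ of discriminant $D$. We prove that every non-CM point of the Shimura curve $X_1^D(N)$ has degree $\gg_{D,\epsilon}N^{1/2-\epsilon}$. The proof rests on an almost-orthogonality estimate for the Galois conjugates and Hecke translates of a point under the height pairing. It follows that an abelian surface with geometric endomorphism algebra $B$ over a number field of degree $d$ has $O_{D,\epsilon}(d^{8+\epsilon})$ rational torsion points. The previous bound was exponential in $d$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $B$ be an indefinite quaternion division algebra over $\Q$ with discriminant $D$ and maximal order $\cO$. For $d\geq1$, let $T_B(d)$ be the supremum of $\#A(K)_{\tors}$, where $K$ runs over the number fields of degree at most $d$ and $A$ runs over the abelian surfaces over $K$ with $\End(A_{\overline K})\otimes\Q\cong B$. Such surfaces are geometrically simple. For $N\geq4$ coprime to $D$, let $X_1^D(N)$ be the Shimura curve over $\Q$ which classifies abelian surfaces $A$ with an action of $\cO$ and an $\cO$-linear embedding $(\Z/N\Z)^2\hookrightarrow A$.

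The model for the study of $T_B(d)$ is the case of an elliptic curve $E$ over a field $K$ of degree $d$. Merel \cite{Merel} bounded $\#E(K)_{\tors}$ in terms of $d$, and a well-known conjecture asserts that the bound can be taken to be polynomial (see \cite[Section 1]{CP}). When $E$ has potentially good reduction everywhere, Hindry and Silverman \cite{HS} proved that
\begin{equation}
\label{eqn:HS}
\#E(K)_{\tors}\ll d\log 2d.
\end{equation}
Silverberg \cite{Silverberg} obtained polynomial bounds for CM abelian varieties of any fixed dimension.

The surfaces counted by $T_B(d)$ also have potentially good reduction everywhere. The local bounds of Clark and Xarles \cite{CX} therefore apply, and they yield
\begin{equation}
\label{eqn:CX}
T_B(d)\leq e^{O(d)}.
\end{equation}
When $d=1$ and the geometric endomorphism ring is maximal, Laga, Schembri, Shnidman, and Voight \cite{LSSV} found the optimal bound, which is $18$. The proof of \eqref{eqn:HS} does not extend to these surfaces. It uses the fact that an elliptic curve with integral $j$-invariant and large height is close to the cusp at some archimedean place, whereas $X_1^D(N)$ has no cusps. Transcendence methods give bounds that are polynomial in $d$, but they also involve the height of $A$; see Masser \cite{Masser} and Gaudron and R\'emond \cite{GR}.

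We prove a lower bound for the degree of a point of $X_1^D(N)$ that is polynomial in $N$ and independent of the height.

\begin{theorem}
\label{thm:degree}
Fix $\epsilon>0$. If $N\geq4$ is coprime to $D$ and $P\in X_1^D(N)(\Qb)$ is not a CM point, then
\[
[\Q(P):\Q]\gg_{D,\epsilon}N^{\frac12-\epsilon}.
\]
\end{theorem}

\begin{remarks}~
\begin{enumerate}[1.]
\item The bound \eqref{eqn:CX} gives only $[\Q(P):\Q]\gg\log N$.
\item We do not expect the exponent $\frac12$ to be optimal. The conjectures for elliptic curves in \cite{CP} suggest that it can be replaced by $1$.
\item The proof is outlined in Section \ref{subsec:strategy}, where we also describe its relation to earlier work. Its main new ingredient is Proposition \ref{prop:main}.
\end{enumerate}
\end{remarks}

As an application, we replace \eqref{eqn:CX} with a polynomial bound. We do not assume that the endomorphism ring is maximal or that the endomorphisms are defined over $K$.

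\begin{theorem}
\label{thm:torsion}
Fix $\epsilon>0$. If $K$ is a number field of degree $d$ and $A/K$ is an abelian surface with $\End(A_{\overline K})\otimes\Q\cong B$, then
\[
\#A(K)_{\tors}\ll_{D,\epsilon}d^{8+\epsilon}.
\]
Moreover, every prime divisor $p$ of $\#A(K)_{\tors}$ satisfies $p\ll_{D,\epsilon}d^{2+\epsilon}$.
\end{theorem}

\begin{remark}
To our knowledge, this is the first bound polynomial in the degree of the number field for a non-isotrivial family of geometrically simple abelian varieties of dimension greater than one. Unlike \eqref{eqn:CX}, it is not uniform in $D$.
\end{remark}

\subsection*{Notation}
Implied constants may depend on $D$ and $\epsilon$, and on nothing else. We put $\CC_\infty=\CC$. If all objects in an expression are defined over a number field $F$, then $\sum_v$ means $[F:\Q]^{-1}\sum_{p\leq\infty}\sum_{v:F\to\CC_p}$. We write $v\mid n$ if $v$ lies over a prime divisor of $n$, and $v\mid D\infty$ if $v\mid D$ or $v$ is archimedean. The letter $m$ always denotes a positive integer coprime to $DN$.

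\subsection*{Overview of the paper}
Section \ref{sec:prelim} collects the facts that we need about Shimura curves, their Jacobians, and theta functions. Section \ref{sec:heights} expresses the N\'eron--Tate pairing through nonnegative local kernels. We prove Theorem \ref{thm:degree} in Section \ref{sec:proof} and deduce Theorem \ref{thm:torsion} in Section \ref{sec:torsion}.

\section{Properties of Shimura curves}
\label{sec:prelim}

See \cite{BC,Buzzard} for the moduli problems and integral models that appear below.

\subsection{Isogenies}
An \emph{$\cO$-surface} is an abelian scheme of relative dimension two with an action of $\cO$, special in the sense of Drinfeld at the primes dividing $D$. Homomorphisms of $\cO$-surfaces are always $\cO$-linear. Once we fix a square root of $-D$ in $\cO$, each $\cO$-surface has a canonical principal polarization. If $\varphi\in\Hom(A,A')$ has adjoint $\varphi^\dagger$, then $\varphi^\dagger\varphi$ is an integer $\rdeg\varphi\geq0$, and $\deg\varphi=(\rdeg\varphi)^2$. Over a field, $\rdeg$ is a positive definite quadratic form on $\Hom(A,A')$, which has rank at most $4$. A non-CM $\cO$-surface over $\Qb$ is simple, and for such surfaces $\Hom(A,A')$ has rank at most $1$.

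For $p\nmid D$, identify $\cO\otimes\Z_p$ with $M_2(\Z_p)$, and put $\ee=\mathrm{diag}(1,0)$. A structure of level $N$ on $A$ is the same as a point $x\in\ee A[N]$ of order $N$. The group $\cO x$ has order $N^2$. Hence, over a field in which $N$ is invertible,
\begin{equation}
\label{eqn:gap}
\varphi(x)=0\quad\Longrightarrow\quad N\mid\rdeg\varphi.
\end{equation}

There is an archimedean counterpart. For $\cO$-surfaces $A,A'$ over $\CC$, let $\gamma:A(\CC)\to A'(\CC)$ be an $\cO$-linear homomorphism of real tori. Put $\|\gamma\|^2=\frac14\mathrm{tr}(\gamma^*\gamma)$, computed on the real tangent spaces with the metrics given by the polarizations. A holomorphic $\gamma$ is a similitude with $\|\gamma\|^2=\rdeg\gamma$. Since $B$ is a division algebra, every nonzero $\gamma$ is a covering, and its degree is at most $\|\gamma\|^4$. Thus
\begin{equation}
\label{eqn:gap_infty}
\gamma(x)=0\quad\Longrightarrow\quad\gamma=0\ \text{ or }\ \|\gamma\|^2\geq N.
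\end{equation}

\subsection{Integral models}
The curve $X_1^D(N)$ is smooth, projective, and geometrically connected. It is the generic fibre of a fine moduli scheme $\cX(N)$, which is projective over $\Z[1/N]$ and smooth over $\Z[1/DN]$. At a prime $\ell\mid D$, the \v{C}erednik--Drinfeld uniformization shows that $\cX(N)$ is regular and semistable for $N\geq5$. Each component of the geometric special fibre is a projective line containing $\ell+1$ nodes. The dual graph is connected. By the Jacquet--Langlands correspondence and the Ramanujan bound in weight two, its eigenvalues other than $\pm(\ell+1)$ have modulus at most $2\sqrt\ell$.

Fix distinct primes $q_1,q_2\geq5$ not dividing $D$. Replacing $N$ with $\mathrm{lcm}(N,q_1q_2)$ and lifting $P$ multiplies its degree by $O(1)$. We therefore assume until the end of Section \ref{sec:proof} that $q_1q_2\mid N$. Write
\[
X=X_1^D(N),\qquad X_0=X_1^D(q_1q_2),
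\]
and let $V\leq N^2$ be the degree of the \'etale cover $X\to X_0$. The surface $X(\CC)$ is compact and hyperbolic, with volume $\asymp V$ and injectivity radius $\gg1$. Its first positive Laplace eigenvalue is at least $\frac3{16}$, by the theorems of Selberg and Jacquet--Langlands. Parallel transport along a geodesic of length $\rho$ gives an isomorphism $\iota$ of real tori which respects the level structures and satisfies $\|\iota\|^2=\cosh\rho$.

For a prime $p$, put $q=q_1$ if $p\neq q_1$, and $q=q_2$ otherwise. We metrize the cotangent bundle $\Omega$ of $X$ at $p$ by pulling back the relative dualizing sheaf of $\cX(q)$, and at infinity by the hyperbolic metric. The associated height is
\[
h(P)=-\sum_v\log\|dz\|_v(P),
\]
where $z$ is a local parameter at $P$. It depends only on the Galois orbit of the image of $P$ in $X_0$.

\subsection{Hecke operators}
For $P=(A,x)$, define $T_mP=\sum_C(A/C,x\bmod C)$, where $C$ runs over the $\sigma(m)$ subgroups of $A$ of order $m^2$ that are stable under $\cO$. For $c\in(\Z/N\Z)^\times$, define $\langle c\rangle P=(A,cx)$. These operators commute and are defined over $\Q$. The transpose of $T_m$ is $\langle m\rangle^{-1}T_m$.

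Let $J$ be the Jacobian of $X$, and let $\langle\cdot,\cdot\rangle$ be its N\'eron--Tate pairing. By the Eichler--Shimura relation, the Jacquet--Langlands correspondence, and Faltings' isogeny theorem, $J$ is isogenous over $\Q$ to a product of abelian varieties $A_f$. Here $f$ is a newform of weight two and level dividing $DN$, and $T_m$ acts on $A_f$ through the Fourier coefficient $a_f(m)$. Kato \cite[Corollary 14.3]{Kato} proved that $A_f(\Q)$ is finite if $L(1,f)\neq0$. By a theorem of Shimura, this condition depends only on the Galois orbit of $f$.

\begin{lemma}
\label{lem:kato}
Fix a smooth function $W:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. If $M=N^{1+\epsilon}$ and $N$ is sufficiently large, then
\[
\sum_m\frac{W(m/M)}{m}\langle T_mE,E\rangle\leq\frac12\langle E,E\rangle\qquad\text{for all }E\in J(\Q).
\]
\end{lemma}

\begin{proof}
The $T_m$ are commuting normal operators on $J(\Q)\otimes\CC$, and each system of eigenvalues comes from a newform $f$ with $L(1,f)=0$. Let $L^*$ be $L$ with the Euler factors at $p\mid DN$ removed, and let $\widetilde W$ be the Mellin transform of $W$. Then
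\[
\sum_m\frac{W(m/M)}{m}a_f(m)=\frac1{2\pi i}\int_{(1)}L^*(1+s,f)\widetilde W(s)M^s\,ds.
\]
The only pole of $\widetilde W$ is a simple pole at $s=0$, which is cancelled. We move to the line $\mathrm{Re}(s)=-\frac12$. There the convexity bound and Deligne's bound give $L^*(1+s,f)\ll(N|s|^2)^{1/2+\epsilon/4}$ (see \cite[Chapter 5]{IK}). Hence the sum is $O(N^{-\epsilon/4})$.
\end{proof}

\subsection{Theta functions}
\label{subsec:theta}
Let $\cL$ be the line bundle on the universal $\cO$-surface over $X_0$ obtained by pulling back the square of the Poincar\'e bundle along the graph of the polarization. It is symmetric and rigidified, and it induces four times the principal polarization. On each fibre it is very ample and normally generated \cite{Mumford}, and $h^0(\cL^a)=16a^2$. We give $\cL$ its canonical metrics, for which the isomorphisms $[n]^*\cL\cong\cL^{n^2}$ are isometries. In particular, $y^*\cL^{N^2}$ is isometrically trivial for every $N$-torsion section $y$.

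Since $\Omega$ is ample on $X_0$, we may fix $k_0\geq1$ and finitely many global sections $\vartheta_u$ of $\cL\otimes\Omega^{k_0}$, defined over $\Q$, which span $H^0(\cL)$ on every fibre. Their norms are bounded at every place, and they are bounded by $1$ at all but finitely many places. A \emph{monomial of degree $a$} is a product
\[
\prod_{\nu=1}^{n}[2^{i_\nu}]^*\vartheta_{u_\nu},\qquad\text{where}\quad\sum_{\nu=1}^n4^{i_\nu}=a\quad\text{and}\quad n\leq12(1+\log_4a).
\]
It is a section of $\cL^a\otimes\Omega^{k_0n}$. If $a\leq N$, then $k_0n\ll\log N$, and its norm at $v$ is at most $N^{C_v}$. Here the constants $C_v\geq0$ depend only on $D$ and the prime below $v$, and almost all of them vanish.

\begin{lemma}
\label{lem:monomials}
The monomials of degree $a$ span $H^0(A,\cL^a)$ for every fibre $A$.
\end{lemma}

\begin{proof}
For $a\leq12$, this follows from normal generation. Otherwise, write $a=4a'+k$ with $9\leq k\leq12$ and $a'\geq1$. The sheaf $\mathcal F=[2]_*\cL^k$ satisfies $H^i(\mathcal F\otimes\cL^{-i})=H^i(\cL^{k-4i})=0$ for $i=1,2$. By Castelnuovo--Mumford regularity, $H^0(\mathcal F)\otimes H^0(\cL^{a'})$ surjects onto $H^0(\mathcal F\otimes\cL^{a'})$. In other words, $H^0(\cL^a)=H^0(\cL^k)\cdot[2]^*H^0(\cL^{a'})$. The lemma follows by induction.
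\end{proof}

We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Philippon}. Recall that the Euler characteristic $\chi$ of an ample line bundle on a complex abelian variety is the volume of the variety for the Riemann form.

\begin{lemma}
\label{lem:philippon}
Let $A,A'$ be $\cO$-surfaces over $\CC$, and let $(G,\cM)$ be $(A,\cL^a)$ or $(A\times A',\cL^a\boxtimes\cL^b)$ with $a,b\geq1$. Let $\Sigma\subseteq G$ be a finite set containing $0$. If a nonzero section of $\cM$ vanishes at every sum of $\dim G$ elements of $\Sigma$, then there exists an abelian subvariety $G_0\neq G$ such that
\[
\#\big((\Sigma+G_0)/G_0\big)\,\chi(\cM|_{G_0})\ll\chi(\cM).
\]
\end{lemma}

\section{Local heights}
\label{sec:heights}

We use potential theory on the Berkovich curves $X_v$ over $\CC_p$; see \cite{Thuillier}. For finite $v$, let $S_v\subset X_v$ be the finite set of points lying over the generic points of the special fibre of $\cX(q)$. It is a single point if $v\nmid DN$, and it is the vertex set of the dual graph of $\cX(N)$ if $v\mid D$.

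Let $j_v$ be the Green function of $X_v\setminus S_v$. Thus $j_v(P,\cdot)$ vanishes on $S_v$, is harmonic away from $S_v\cup\{P\}$, and has the singularity $-\log|z|_v$ at $P$. The kernel $j_v$ is symmetric and nonnegative, and it vanishes unless both points lie in the same component $U$ of $X_v\setminus S_v$. We have $dd^cj_v(P,\cdot)=\nu_P-\delta_P$ for a probability measure $\nu_P$ on $S_v$. If $f$ is analytic on $U$ with $|f|_v\leq1$, then the maximum principle gives
\begin{equation}
\label{eqn:max}
\sum_{R\in U}\ord_R(f)j_v(R,Q)\leq-\log|f(Q)|_v,\qquad Q\in U.
\end{equation}

For $v\mid D\infty$, let $\mu_v$ be the uniform probability measure on $S_v$ or the normalized hyperbolic measure. The curvature of $\Omega$ at $v$ is $(\deg\Omega)\mu_v$. Let $g_v$ be the Green function determined by $dd^cg_v(P,\cdot)=\mu_v-\delta_P$ and $\int g_v(P,\cdot)d\mu_v=0$. If $v\mid D$, then $\nu_P$ is supported on the one or two components through the reduction of $P$, and a comparison of Laplacians gives
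\begin{equation}
\label{eqn:balayage}
g_v(P,Q)-j_v(P,Q)=\int g_v(w,Q)\,d\nu_P(w)=\iint g_v\,d\nu_P\,d\nu_Q.
\end{equation}

\begin{lemma}
\label{lem:kappa}
There is a constant $C=C(D)$ such that if $\kappa=C(\log N)/V$, then $g_v\geq-\kappa$ for all $v\mid D\infty$.
\end{lemma}

\begin{proof}
At infinity, we have $g_v=2\pi\int_0^\infty(k_t-\vol(X)^{-1})dt$, where $k_t\geq0$ is the heat kernel. The kernel $k_1$ is bounded by that of $X_0$. The spectral gap therefore gives $k_t-\vol(X)^{-1}\ll e^{-3t/16}$ for $t\geq1$. We use this bound for $t\geq11\log N$, and $k_t\geq0$ for smaller $t$.

If $v\mid\ell\mid D$, then it suffices by \eqref{eqn:balayage} to bound $g_v$ on $S_v\times S_v$. There it equals $\log\ell\int_0^\infty(k_t-1/\#S_v)dt$, where $0\leq k_t\leq1$ is the heat kernel of the dual graph. Since $\#S_v\asymp V$ and the spectral gap is at least $\ell+1-2\sqrt\ell$, the same argument applies.
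\end{proof}

Define the nonnegative kernels
\[
i_v=\begin{cases}g_v+\kappa&\text{if $v\mid D\infty$,}\\ j_v&\text{otherwise,}\end{cases}\qquad\text{and put}\quad i(P,Q)=\sum_vi_v(P,Q)\quad(P\neq Q).
\]
On the diagonal, we set $i_v(P,P)=\lim_{Q\to P}(i_v(P,Q)+\log|z(Q)|_v)$, and similarly for $j_v$. By the product formula, $i(P,P)=\sum_vi_v(P,P)$ is independent of the local parameter $z$. We extend $i$ bilinearly to divisors. It is invariant under each $\langle c\rangle$. We will repeatedly use the bound
\begin{equation}
\label{eqn:mean}
V\int i_v(\cdot,Q)\,d\mu_v=V\kappa\ll\log N,\qquad v\mid D\infty.
\end{equation}

\begin{lemma}
\label{lem:NT}
Let $N_0$ be the largest integer whose square divides $N$, and let $c\in(\Z/N\Z)^\times$ satisfy $c\equiv1\pmod{N_0}$. If $E_0$ is a divisor, $E=E_0-\langle c\rangle E_0$, and $E'$ is a divisor of degree zero, then $\langle E',E\rangle=-i(E',E)$.
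\end{lemma}

\begin{proof}
By N\'eron's decomposition of the height pairing \cite{Gross}, it suffices to show that $dd^ci_v(E,\cdot)=-\delta_E$ for every $v$. If $v\nmid N$, this holds because $\deg E=0$. If $v\mid N$, it suffices to show that $\langle c\rangle$ fixes each point of $S_v$, for then $\nu_{\langle c\rangle P}=\nu_P$ for all $P$.

Let $v\mid p$ and $p^a\|N$. The curve $X_1^D(N/p^a)$ has good reduction, so $S_v$ lies over a single point $o$ of it. The $p$-divisible group $\ee A[p^\infty]$ is ordinary at $o$. Consider the bases of its Tate module which have a fixed Weil pairing and whose first vector generates the connected part. They form a torsor under the upper triangular subgroup $\mathcal B$ of $\mathrm{SL}_2(\Z_p)$. The $p$-part of the level structure thus attaches to each point of $S_v$ a $\mathcal B$-orbit in $(\Z/p^a\Z)^2$.

The monodromy group at $o$ is all of $\mathcal B$. Indeed, it contains the unipotent radical by Serre--Tate theory, and it surjects onto the diagonal torus by Igusa's theorem. (See \cite[Chapters 12 and 13]{KM}, whose arguments use only the deformation theory of the $p$-divisible group, and compare \cite[Section 9]{Carayol}.) Hence a point of $S_v$ is determined by its orbit.

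Given $(u,w)\in(\Z/p^a\Z)^2$, write $p^k=\gcd(w,p^a)$. Since $c\equiv1\pmod{p^{\min(k,a-k)}}$, there is a unit $\alpha$ with $\alpha\equiv c\pmod{p^k}$ and $\alpha\equiv c^{-1}\pmod{p^{a-k}}$. Then $(cu,cw)=(\alpha u+\beta w,\alpha^{-1}w)$ for some $\beta$. So multiplication by $c$ preserves each orbit.
\end{proof}

\begin{lemma}
\label{lem:diagonal}
For all $P\in X(\Qb)$, we have $i(P,P)\leq-h(P)+O(\log N)$.
\end{lemma}

\begin{proof}
Let $v$ be finite. The component of $X_v\setminus S_v$ containing $P$ maps to a residue disc or annulus of $\cX(q)$, with standard coordinate $\tau$. By \eqref{eqn:max} applied to $\tau-\tau(P)$, we have
\[
j_v(P,P)\leq\log\|dz\|_v-\log\|d\tau\|_v.
\]
On a disc, $\|d\tau\|_v=1$. An annulus occurs only if $v\mid\ell\mid D$, and then $\|d\tau\|_v\geq1/\ell$. For $v\mid D$, we also have $i_v-j_v\ll\log N$ by \eqref{eqn:balayage} and \eqref{eqn:mean}.

At infinity, let $\tau$ be the coordinate of the Poincar\'e disc centered at $P$. The function $i_v(P,\cdot)+\log|\tau|$ is subharmonic on an embedded disc of fixed radius. Its value at $P$ is at most $O(\log N)$ by the mean value inequality and \eqref{eqn:mean}. Hence $i_v(P,P)\leq\log\|dz\|_v+O(\log N)$. We now sum over $v$.
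\end{proof}

\begin{lemma}
\label{lem:liouville}
Let $P,Q\in X(\Qb)$ and $k_1,k_2\geq0$. If $s\in\Omega_P^{k_1}\otimes H^0(X_{\Qb},\Omega^{k_2})$ and $s(Q)\neq0$, then
\[
\sum_R\ord_R(s)\,i(R,Q)\leq k_1h(P)+k_2h(Q)+\sum_v\log\sup\|s\|_v+O(k_2\log N).
\]
\end{lemma}

\begin{proof}
If $v\nmid D\infty$, then $\Omega$ is isometrically trivial on each component of $X_v\setminus S_v$. By \eqref{eqn:max}, the contribution of $v$ to the left side is at most $\log\sup\|s\|_v-\log\|s(Q)\|_v$. If $v\mid D\infty$, then the Poincar\'e--Lelong formula gives
\[
\sum_R\ord_R(s)g_v(R,Q)=\int\log\|s\|_v\,d\mu_v-\log\|s(Q)\|_v.
\]
Passing from $g_v$ to $i_v$ adds $\kappa k_2\deg\Omega\ll k_2\log N$. Finally, $-\sum_v\log\|s(Q)\|_v=k_1h(P)+k_2h(Q)$.
\end{proof}

\section{Proof of Theorem \ref{thm:degree}}
\label{sec:proof}

\subsection{Overview of the strategy}
\label{subsec:strategy}
Let $P$ have degree $d$. The sum of its conjugates gives a rational point of $J$, to which Lemma \ref{lem:kato} applies. We expand the resulting quadratic form as one does in the large sieve. By Lemma \ref{lem:diagonal}, the diagonal contributes $\gg dh(P)$. This must be cancelled by the off-diagonal terms, which are governed by
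\[
I_Y(P,Q)=\sum_{m\leq Y}\ \sum_{R\in T_mP,\ R\neq Q}i(R,Q).
\]
The next proposition shows that each pair of conjugates contributes only about $h(P)/\sqrt N$ once $h(P)$ is large. The cancellation is therefore impossible unless $d$ is at least about $\sqrt N$.

\begin{proposition}
\label{prop:main}
Let $P,Q\in X(\Qb)$ be non-CM points, and put $H=\max\{h(P),h(Q),\log N\}$. If $Y$ is an integer with $1\leq Y\leq N^2$, then
\[
I_Y(P,Q)\ll N^\epsilon\Big(1+\frac YN\Big)^2\Big(H\sqrt{\frac YN}+Y\Big).
\]
\end{proposition}

To prove it, we evaluate theta functions on the product of the two abelian surfaces at the torsion points given by the level structures. The resulting determinant has small height, but it vanishes to high order on all of the divisors $T_mP$ at once. If every such determinant vanishes at $Q$, then the zero estimate produces an isogeny, and we use it to bound $I_Y(P,Q)$ place by place.

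The use of quotients of rank zero is as in the work of Mazur, Kamienny, and Merel \cite{Merel}. Parent \cite{Parent} proposed using them to bound heights through Arakelov theory. Assuming Brumer's conjecture, he obtained the height bound $O(p^5\log p)$ for quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\Q)$. Comparing an upper bound for the height with a lower bound from transcendence theory is the strategy of Bilu and Parent \cite{BiluParent}. Our determinants are in the tradition of Bombieri and Pila \cite{BP}. See also Looper and Yap \cite{LY} for related methods for torsion points over function fields.

\subsection{Spacing of Hecke translates}
In Sections \ref{subsec:generic} and \ref{subsec:degenerate}, as well as here, we write $P=(A,x)$ and $Q=(A',x')$. We assume that $Y\leq c_0N$, where $c_0=c_0(D)\leq\frac18$ is sufficiently small. Let $\mathcal R$ be the collection of all points of the divisors $T_mP$ with $m\leq Y$, indexed by the subgroups $C$. For $R\in\mathcal R$, let $\varphi_R:A\to A_R$ be the quotient map, so that $R=(A_R,\varphi_Rx)$.

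\begin{lemma}
\label{lem:spacing}
At each archimedean place, the members of $\mathcal R$ are at pairwise distance at least $1$. If $v\mid D$ and $w\in S_v$, then $\sum_{R\in\mathcal R}\nu_R(w)\ll1$.
\end{lemma}

\begin{proof}
Suppose that $R_1$ and $R_2$ are joined by a geodesic of length less than $1$, with parallel transport $\iota$. Then $\gamma=\varphi_{R_1}-\iota\varphi_{R_2}$ kills $x$, and $\|\gamma\|^2\leq2Y(1+\cosh1)<N$. By \eqref{eqn:gap_infty}, $\gamma=0$. So $\varphi_{R_1}$ and $\varphi_{R_2}$ have the same kernel.

Let $v\mid\ell\mid D$. Let $w_0$ be one of the at most two components through the reduction of $P$, and let $y$ be a node on $w_0$. The Hecke correspondences are finite \'etale at $\ell$, and $w_0$ is simply connected. Hence each subgroup $C$ defines a map from $w_0$ onto a component $w_C$, which sends $y$ to a node $y_C$. Since $4Y<N$, the argument above with \eqref{eqn:gap} in place of \eqref{eqn:gap_infty} shows that the nodes $y_C$ are distinct. Thus $w=w_C$ for at most $\ell+1$ subgroups $C$. The measure $\nu_R$ is supported on the corresponding components $w_C$, so the sum is at most $2(\ell+1)$.
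\end{proof}

We now set
\begin{gather*}
b=\lfloor\sqrt{c_0N/Y}\rfloor,\qquad a=bY,\qquad G=A\times A',\qquad\cM=\cL^a\boxtimes\cL^b,\\
r=\chi(\cM)=256b^4Y^2\leq256c_0^2N^2,\qquad\Sigma=\cO\cdot(x,x')\subset G.
\end{gather*}
The group $\Sigma$ has order $N^2$. We call $(P,Q)$ \emph{degenerate} if a nonzero section of $\cM$ vanishes on $\Sigma$.

\subsection{The nondegenerate case}
\label{subsec:generic}

\begin{lemma}
\label{lem:generic}
If $(P,Q)$ is not degenerate, then $I_Y(P,Q)\ll(H\log N)/b$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:monomials}, $H^0(G,\cM)$ has a basis $F_\alpha\boxtimes F'_\alpha$, where $1\leq\alpha\leq r$ and $F_\alpha,F_\alpha'$ are monomials of degrees $a,b$. By hypothesis, there exist $u_1,\ldots,u_r\in\cO$ such that
\[
\Delta(Q')=\det\big(F_\alpha(u_\beta x)F'_\alpha(u_\beta x_{Q'})\big)_{\alpha,\beta},\qquad Q'=(A_{Q'},x_{Q'})\in X,
\]
does not vanish at $Q'=Q$. By Section \ref{subsec:theta}, $s=\Delta^{N^2}$ is a section as in Lemma \ref{lem:liouville}, and each of $k_1$, $k_2$, and $\sum_v\log\sup\|s\|_v$ is at most $O(N^2r\log N)$.

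We claim that
\begin{equation}
\label{eqn:order}
\ord_R\Delta\geq\tfrac34rb\qquad\text{for all }R\in\mathcal R.
\end{equation}
Let $R\in T_mP$, and let $t$ be a local parameter at $R$. Let $\mathcal G$ be the product of $A$ with the universal surface over $\Qb[[t]]$, and extend $\cM$ to $\mathcal G$ by the same formula. The graph $\Gamma$ of $\varphi_R$ lies in the special fibre of $\mathcal G$; let $\mathcal I$ be its ideal sheaf. The conormal bundle $\mathcal I/\mathcal I^2$ has rank $3$ and is an iterated extension of trivial line bundles. Also, $h^0(\cM|_\Gamma)=16(a+mb)^2\leq64b^2Y^2$. Filtering by powers of $\mathcal I$, we obtain
\[
\dim H^0(\mathcal G,\cM/\mathcal I^b\cM)\leq\binom{b+2}{3}64b^2Y^2\leq64b^5Y^2=\frac{rb}4.
\]

Each section $(u_\beta x,u_\beta x_{Q'})$ of $\mathcal G$ meets $\Gamma$ at $t=0$, so it pulls $\mathcal I$ back into $(t)$. Evaluation along these $r$ sections modulo $t^b$ therefore factors through $\cM/\mathcal I^b\cM$. It follows that the rows of our matrix generate a submodule of $(\Qb[t]/t^b)^r$ of length at most $rb/4$. The cokernel of the matrix over $\Qb[[t]]$ then has length at least $3rb/4$. This length is $\ord_R\Delta$, which proves \eqref{eqn:order}.

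The members of $\mathcal R$ are distinct points by Lemma \ref{lem:spacing}. We apply Lemma \ref{lem:liouville} and discard the other zeros of $s$ by nonnegativity. This gives $N^2rb\,I_Y(P,Q)\ll N^2rH\log N$.
\end{proof}

\subsection{The degenerate case}
\label{subsec:degenerate}

\begin{lemma}
\label{lem:isogeny}
If $(P,Q)$ is degenerate, then there exist an $\cO$-surface $A''$, homomorphisms $\psi_1:A\to A''$ and $\psi_2:A'\to A''$ with $\psi_2\neq0$, and a factorization $N=kN'$ such that $k(\psi_1x+\psi_2x')=0$. Moreover, if $n_i=\rdeg\psi_i$ and $n_0=2(n_1+Yn_2)$, then
\begin{equation}
\label{eqn:n0}
n_0\leq N'/2\qquad\text{and}\qquad n_0^2\ll N'Y.
\end{equation}
\end{lemma}

\begin{proof}
The implied constants in this proof do not depend on $c_0$. Lemma \ref{lem:philippon} gives an abelian subvariety $G_0\neq G$ with $I\chi(\cM|_{G_0})\ll r$, where $I=[\Sigma:\Sigma\cap G_0]$. Since $r\leq256c_0^2N^2$ and $c_0$ is small, $G_0\neq0$. As $A$ and $A'$ are simple, $G_0$ is a simple surface.

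Fix finitely many units $u\in\cO^\times$ which span $B$. Each of them preserves $\Sigma$ and has bounded operator norm on the tangent space of $G$. Suppose that $uG_0\neq G_0$. Then the addition map $G_0\times uG_0\to G$ is an isogeny, and Hadamard's inequality for volumes gives
\[
\#(G_0\cap uG_0)\,r\leq\chi(\cM|_{G_0})\chi(\cM|_{uG_0})\ll\chi(\cM|_{G_0})^2.
\]
Hence $N^2\leq I^2\#(G_0\cap uG_0)\ll r$, which is false for small $c_0$. So $G_0$ is stable under $\cO$.

Let $\psi=(\psi_1,\psi_2)$ be the quotient map from $G$ to $A''=G/G_0$, and let $k$ be the order of $\psi(x,x')$. Then $I=k^2$. For the metrics given by $\cM$ and $\cL$, the map $\psi\psi^*$ is the scalar $n_1/a+n_2/b$. Comparing volumes, we find that
\[
\chi(\cM|_{G_0})=\frac r{16}\Big(\frac{n_1}a+\frac{n_2}b\Big)^2=4b^2n_0^2.
\]
Therefore $kn_0\ll bY$. Since $bY\leq b^2Y\leq c_0N$, we obtain \eqref{eqn:n0}. Finally, if $\psi_2=0$, then $\psi_1$ is an isogeny that kills the point $kx$ of order $N'$. This contradicts \eqref{eqn:gap} and \eqref{eqn:n0}.
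\end{proof}

At primes dividing the level, we need a substitute for \eqref{eqn:gap}.

\begin{lemma}
\label{lem:padic}
Let $\ko$ be the ring of integers of a finite extension of $\Q_p$, and let $\ka=\{z\in\ko:|z|\leq e^{-\eta}\}$ with $\eta>0$. Let $A,A''$ be $\cO$-surfaces over $\ko$, and let $y\in\ee A[N'](\ko)$ have order $N'$, with $N'$ coprime to $D$. If $\theta:A\to A''$ is a homomorphism over $\ko/\ka$ such that $\theta(y)=0$ and $0<n=\rdeg\theta<N'$, then $p\mid N'$ and
\[
\eta\leq\frac{2\gcd(n,N')}{N'}\log\frac1{|N'|}.
\]
\end{lemma}

\begin{proof}
By \eqref{eqn:gap}, the prime-to-$p$ part of $N'$ divides $n$. So $p\mid N'$. The $p$-divisible group $\ee A[p^\infty]$ has dimension one. Let $\Lambda$ be the $p$-primary part of $\Z y$, and let $\Lambda^\circ$ be its intersection with the formal group. Let $\delta$ be the degree of $\theta$ on the formal group of the special fibre. Since $\Lambda/\Lambda^\circ$ injects into the \'etale part of the kernel, $\delta N'/\#\Lambda^\circ$ divides $n$. As $n<N'$ and both $\delta$ and $\#\Lambda^\circ$ are powers of $p$, it follows that
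\[
\delta\leq\tfrac12\#\Lambda^\circ\qquad\text{and}\qquad\delta N'/\#\Lambda^\circ\leq\gcd(n,N').
\]

Lift the power series of $\theta$ to $\ko$ and apply Weierstrass preparation. We get a distinguished polynomial $f$ of degree $\delta$ with $|f(\lambda)|\leq e^{-\eta}$ for all $\lambda\in\Lambda^\circ$. For each root $z$ of $f$, let $\lambda_z$ be a nearest point of $\Lambda^\circ$. The ultrametric inequality gives
\[
\prod_{\lambda\neq\lambda_z}|\lambda-z|\geq\prod_{\lambda\neq\lambda_z}|\lambda-\lambda_z|=\prod_{\lambda\neq0}|\lambda|\geq|N'|.
\]
The last step holds because the nonzero $\lambda$ are distinct roots of the integral power series $[N'](T)/T$, whose constant term is $N'$. We multiply over the roots $z$ and omit the factors, all at most $1$, for which $\lambda$ is one of the points $\lambda_z$. The result is $e^{-\eta(\#\Lambda^\circ-\delta)}\geq|N'|^\delta$, and the lemma follows.
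\end{proof}

\begin{lemma}
\label{lem:degenerate}
If $(P,Q)$ is degenerate, then $I_Y(P,Q)\ll N^\epsilon Y$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem:isogeny}. Throughout, $R$ runs over $\mathcal R\setminus\{Q\}$. Given an identification $\iota$ of $A_R$ with $A'$ (as real tori, or modulo an ideal) which sends $\varphi_Rx$ to $x'$, we put
\[
\theta=\psi_1+\psi_2\iota\varphi_R.
\]
Then $\theta$ kills the point $kx$, which has order $N'$.

\emph{Archimedean places.} Suppose that $R$ is at distance less than $1$ from $Q$, and let $\iota$ be parallel transport. Then $\|\theta\|^2\leq n_0\cosh1<N'$, so $\theta=0$ by \eqref{eqn:gap_infty}. This makes $\iota$ holomorphic, contrary to $R\neq Q$. By Lemma \ref{lem:spacing}, the discs of a small fixed radius about the points $R$ are therefore embedded, disjoint, and do not contain $Q$. The function $i_v(\cdot,Q)$ is nonnegative on $X(\CC)$ and subharmonic on these discs. By \eqref{eqn:mean}, $\sum_Ri_v(R,Q)\ll\log N$.

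\emph{Reduction to $j_v$.} If $v\mid D$, then \eqref{eqn:balayage}, Lemma \ref{lem:spacing}, and \eqref{eqn:mean} give
\[
\sum_R\big(i_v(R,Q)-j_v(R,Q)\big)\ll\sum_{w\in S_v}i_v(w,Q)\ll\log N.
\]
It remains to bound the sum of $\eta=j_v(R,Q)$ over all $R$ and all finite $v$.

Suppose that $\eta>0$. Let $\ko$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and define $\ka$ as in Lemma \ref{lem:padic}. Let $\cX$ be the normalization of $\cX(q)_\ko$ in $X$. It carries the universal surface, and the universal point of order $N$ extends to a section over $\cX$ by normality. The component of $X_v\setminus S_v$ containing $R$ and $Q$ reduces to a single closed point of $\cX$. If $f$ is regular near that point, then $|f(Q)-f(R)|_v\leq e^{-\eta}$ by \eqref{eqn:max}. Hence $R$ and $Q$ agree in $\cX(\ko/\ka)$. This gives an identification $\iota$ over $\ko/\ka$, and $\rdeg\theta\leq n_0<N'$.

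\emph{The terms with $\theta\neq0$.} By Lemma \ref{lem:padic}, these occur only for $v\mid N'$. Fix such a $v$. The kernel of $\varphi_R$ has order prime to $p$, and $\psi_2$ is an isogeny. So the reduction of $\theta$ to the residue field determines $R$. A positive definite integral quadratic form in at most four variables represents $n$ in $O(n^{1+\epsilon})$ ways, uniformly in the form. (Take a reduced basis for the lattice spanned by the solutions, fix all but two coordinates, and use the divisor bound.) By Lemma \ref{lem:padic} and \eqref{eqn:n0}, these terms contribute
\[
\ll\frac{\log N}{N'}\sum_{n\leq n_0}n^{1+\epsilon}\gcd(n,N')\ll N^{2\epsilon}\frac{n_0^2}{N'}\ll N^{2\epsilon}Y.
\]

\emph{The terms with $\theta=0$.} Here $R\in T_mP$ for the single value $m=n_1/n_2$. Put $\beta=-\psi_2^\dagger\psi_1\varphi_R^\dagger$. This homomorphism is defined in characteristic zero, and $\beta\equiv mn_2\iota\pmod\ka$. If $\beta$ does not kill $A_R[mn_2]$, then it maps some element of this group to a nonzero point which vanishes modulo $\ka$. Otherwise, $\beta/(mn_2)$ is an isomorphism lifting $\iota$. Since $R\neq Q$, the image of $\varphi_Rx$ under this isomorphism differs from $x'$ by a nonzero point which vanishes modulo $\ka$.

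In both cases, a nonzero point of $A'[Nmn_2]$ vanishes modulo $\ka$. A formal group over $\ko$ has no prime-to-$p$ torsion, and it has no nonzero torsion point whose coordinates are all smaller than $|p|$. Hence $\eta\leq-\log|Nmn_2|_v$. Summing over $v$ and $R$, we find that these terms contribute at most $\sigma(m)\log(Nmn_2)\ll N^\epsilon Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
If $Y\leq c_0N$, then $b\gg\sqrt{N/Y}$, and the result follows from Lemmas \ref{lem:generic} and \ref{lem:degenerate}. In general, let $n\ll1+Y/N$ be the least power of $q_1$ with $Y\leq c_0Nn$. The cover $X_1^D(Nn)\to X$ is \'etale of degree $n^2$. If $\widetilde P$ lifts $P$, then $T_m\widetilde P$ pushes forward to $T_mP$. By the uniqueness of Green functions, $j_v(R,Q)=\sum_{\widetilde Q}j_v(\widetilde R,\widetilde Q)$, where $\widetilde R$ lifts $R$ and $\widetilde Q$ runs over the lifts of $Q$. The same identity holds for $g_v$. Also, the constant $\kappa$ for level $N$ is at most $n^2$ times the constant for level $Nn$. Therefore $I_Y(P,Q)\leq\sum_{\widetilde Q}I_Y(\widetilde P,\widetilde Q)$, and the first case applies to each term.
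\end{proof}

\subsection{A lower bound for the height}
Bounds of the following kind are known in much greater generality \cite{GR,Masser}. In our setting, Masser's method gives a short proof.

\begin{lemma}
\label{lem:height}
If $N$ is sufficiently large and $P\in X(\Qb)$ is a non-CM point of degree $d\leq\sqrt N$, then $h(P)\gg N/(d\log N)$.
\end{lemma}

\begin{proof}
Let $P=(A,x)$. Fix an embedding $v_0:\Q(P)\to\CC$, and metrize $A(\CC)$ by the Riemann form of $\cL$. Since $X_0(\CC)$ is compact, the injectivity radius of $A(\CC)$ is $\gg1$. By the pigeonhole principle, the set $\Sigma_0$ of points of $\cO x$ within distance $\frac1{100}$ of the origin has $\gg N^2$ elements. As $A$ is simple, Lemma \ref{lem:philippon} gives an integer $n\leq N$ with $n\gg N$ such that no nonzero section of $\cL^n$ vanishes on $\Sigma_0+\Sigma_0$. Put $r=16n^2$. By Lemma \ref{lem:monomials}, there is a nonzero $r\times r$ determinant $\Delta=\det(F_\alpha(y_\beta))$, where the $F_\alpha$ are monomials of degree $n$ and $y_\beta\in\Sigma_0+\Sigma_0$. It is defined over $\Q(P)$.

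At $v_0$, we view $F_\alpha$ as an entire function on the tangent space $\CC^2$, whose norm at $z$ is $|F_\alpha(z)|e^{-\pi n\|z\|^2/2}$. Lift $y_\beta$ to $z_\beta$ with $\|z_\beta\|\leq\frac1{50}$. At most $r/2$ monomials in two variables have degree less than $2n$. By Taylor expansion, $t\mapsto\det(F_\alpha(tz_\beta))$ therefore vanishes to order at least $rn$ at $t=0$. The Schwarz lemma on $|t|\leq50$ gives
\[
\|\Delta\|_{v_0}\leq50^{-rn}e^{\pi rn/2}N^{O(r)}\leq e^{-rn}N^{O(r)}.
\]
At the other places we use the bounds of Section \ref{subsec:theta}. Now $\Delta^{N^2}$ is a nonzero element of $\Omega_P^{k_1}$ with $0<k_1\ll N^2r\log N$. Hence $k_1h(P)\geq N^2(rn/d-O(r\log N))$, as required.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Let $0<\epsilon<\frac1{10}$, let $N$ be sufficiently large, and put $M=N^{1+\epsilon}$. Suppose that $P=(A,x)$ is a non-CM point of degree $d\leq N^{1/2-5\epsilon}$. Let $E_0$ be the sum of its conjugates. By Lemma \ref{lem:height}, their common height $h$ satisfies $h\geq\sqrt N$.

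We first choose $c$ as in Lemma \ref{lem:NT} so that, for all $m\leq M$, the supports of $\langle c\rangle E_0$ and $\langle c\rangle^{-1}E_0$ are disjoint from that of $T_mE_0$. By Galois conjugation, it suffices to arrange that $\langle c\rangle^{\pm1}Q\notin T_mP$ for each conjugate $Q=(A',x')$ of $P$. Write $\Hom(A,A')=\Z\varphi_0$. If $\langle c\rangle^{\pm1}Q\in T_mP$, then $t\varphi_0x=c^{\pm1}x'$ for an integer $t$ with $|t|\leq\sqrt M$. This integer determines $c^{\pm1}$. Since $c\equiv1\pmod{N_0}$, all such $t$ lie in one residue class modulo $N_0$. The number of excluded $c$ is thus at most
\[
2d(1+2\sqrt M/N_0)\leq6N^{1-4\epsilon}/N_0.
\]
There are at least $\phi(N)/N_0\gg N^{1-\epsilon}/N_0$ admissible $c$, so a suitable one exists.

The divisor $E=E_0-\langle c\rangle E_0$ is defined over $\Q$. By Lemma \ref{lem:NT}, our choice of $c$, and the nonnegativity of $i$ away from the diagonal, we have
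\[
\langle T_mE,E\rangle=-2i(T_mE_0,E_0)+i(T_mE_0,\langle c\rangle E_0)+i(T_mE_0,\langle c\rangle^{-1}E_0)\geq-2i(T_mE_0,E_0)
\]
for $m\leq M$. Put $w_1=\frac12$, and put $w_m=W(m/M)/m$ for $m>1$. Lemma \ref{lem:kato} now gives
\[
\sum_{m\leq M}w_m\,i(T_mE_0,E_0)\geq0.
\]

We expand this sum into terms $w_mi(R,Q)$. By Lemma \ref{lem:diagonal}, $i(R,Q)\leq-h/2$ whenever $R=Q$, and $d$ such terms occur for $m=1$. We bound the terms with $R\neq Q$ by splitting the range of $m$ dyadically and applying Proposition \ref{prop:main} to each of the $d^2$ pairs of conjugates. This yields
\[
\frac{dh}4\ll d^2N^{4\epsilon}\Big(\frac h{\sqrt N}+1\Big)\ll d^2N^{4\epsilon-\frac12}h.
\]
Hence $d\gg N^{1/2-4\epsilon}$, which is a contradiction for large $N$.
\end{proof}

\section{Proof of Theorem \ref{thm:torsion}}
\label{sec:torsion}

We need the following result of Katz \cite[Theorem 1]{Katz}.

\begin{lemma}
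\label{lem:katz}
Let $\mathcal K$ be a compact subgroup of $\mathrm{GL}_2(\Q_p)$, and let $n\geq1$. If $\det(1-g)\equiv0\pmod{p^n}$ for all $g\in\mathcal K$, then there exist $\mathcal K$-stable lattices $\Lambda'\subset\Lambda$ in $\Q_p^2$ such that $\Lambda/\Lambda'$ has order $p^n$ and $\mathcal K$ acts trivially on it.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
We may replace $K$ with $K(A[3])$, which has bounded degree over $K$. All endomorphisms of $A$ are then defined over $K$, so $A$ is isogenous over $K$ to an $\cO$-surface $A_0$. For each prime $p$, the Galois group of $K$ acts on the Tate module of $A_0$ through a homomorphism $\rho_p$ to $(\cO\otimes\Z_p)^\times$. The reduced norm $\mathrm{nrd}\circ\rho_p$ is the cyclotomic character.

Let $e_p$ be the least integer such that $\#A(K)[p^\infty]\leq p^{2e_p}$. For each $g$ in the Galois group, $\#A(K)[p^\infty]$ divides the determinant of $1-g$ on the rational Tate module, which is $\mathrm{nrd}(1-\rho_p(g))^2$. Therefore
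\begin{equation}
\label{eqn:nrd}
\mathrm{nrd}(1-\rho_p(g))\equiv0\pmod{p^{e_p}}.
\end{equation}
Let $w_K$ be the number of roots of unity in $K$, so that $w_K\ll d^{1+\epsilon}$. If $p\mid D$, then $B\otimes\Q_p$ is a division algebra, and \eqref{eqn:nrd} implies that $\rho_p(g)\equiv1\pmod{p^{\lfloor e_p/2\rfloor}}$. Hence $p^{\lfloor e_p/2\rfloor}\mid w_K$.

At the primes $p\nmid D$ with $e_p\geq1$, we apply Lemma \ref{lem:katz} to the image of $\rho_p$. The lattices $\Lambda'$ define an $\cO$-surface $A_1$, isogenous to $A_0$ over $K$, such that
\[
\Z/N_1\Z\times\Z/N\Z\hookrightarrow\ee A_1[N](K),\qquad\text{where}\quad N_1\mid N\quad\text{and}\quad N_1N=\prod_{p\nmid D}p^{e_p}.
\]
The Weil pairing shows that $N_1\mid w_K$. If $N\geq4$, then $A_1$ gives a non-CM point of $X_1^D(N)(K)$. So $N\ll d^{2+\epsilon}$ by Theorem \ref{thm:degree}. Every prime divisor of $\#A(K)_{\tors}$ divides $DN$, which proves the second assertion. Since $N_1$ is coprime to $D$, we also have
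\[
\#A(K)_{\tors}\leq(N_1N)^2\prod_{p\mid D}p^{2e_p}\leq D^2w_K^4N^2\ll d^{8+6\epsilon}.
\]
This proves the first assertion, as $\epsilon$ is arbitrary.
\end{proof}

\end{document}
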